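\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}\newcommand{\Hy}{\mathbb H}\newcommand{\E}{\mathbb E}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\cV}{\mathcal V}\newcommand{\cD}{\mathcal D}\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}\newcommand{\bb}{\mathbf b}
\newcommand{\SO}{\mathrm{SO}}\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\tr}{\operatorname{tr}}\newcommand{\vol}{\operatorname{vol}}
\newcommand{\len}{\operatorname{len}}
\newcommand{\ip}[1]{\langle #1\rangle}

\title{An effective arithmeticity theorem for hyperbolic manifolds with geodesic hypersurfaces}
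\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the totally geodesic hypersurfaces of a closed non-arithmetic hyperbolic manifold of dimension $n\ge4$ have total volume at most $\exp(V^{C\log V})$, where $V-3$ is the volume of the manifold and $C=C(n)$. The bound becomes $\exp(O(\log V)^C)$ when a closed geodesic of length $O(\log V)$ has non-integral trace, or when the trace field has large degree.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

One purpose of quantitative homogeneous dynamics is to put explicit bounds into theorems that were first proved by passing to a limit. The closing lemma of Lindenstrauss, Margulis, Mohammadi, Shah and Wieser \cite{LMMSW} serves this purpose on arithmetic quotients. It enters Wieser's effective form \cite{Wi} of a case of the Mozes--Shah theorem on limits of periodic orbits \cite{MS}, which extends work of Einsiedler, Margulis and Venkatesh \cite{EMV}.

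One of the best known applications of the Mozes--Shah theorem concerns lattices that are not assumed to be arithmetic. Bader, Fisher, Miller and Stover \cite{BFMS} proved that a finite volume hyperbolic manifold with infinitely many maximal totally geodesic submanifolds is arithmetic. Margulis and Mohammadi \cite{MM} proved this independently for closed $3$-manifolds. Both proofs take a limit of periodic measures and then establish a superrigidity theorem, and neither gives a bound. How large can the totally geodesic submanifolds of a non-arithmetic manifold be?

For the hybrid manifolds of Gromov and Piatetski-Shapiro, finiteness was first shown by Fisher, Lafont, Miller and Stover \cite{FLMS}. It was made effective by Lindenstrauss and Mohammadi \cite{LM} in dimension $3$, and by Ohm and Sanchez \cite{OS} for hypersurfaces in all dimensions. These arguments use the arithmetic pieces from which the manifold is glued. Bounds linear in the volume are known for the submanifolds fixed by finite subgroups of the commensurator \cite{BBKS}, and for complex submanifolds of ball quotients \cite{HZ}. For a general real hyperbolic manifold of dimension at least $4$, we know of no earlier explicit bound. We give one here for hypersurfaces of closed manifolds.

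\medskip

Let $n\ge4$, let $G=\SO(n,1)^\circ$, and let $M=\Gamma\backslash\Hy^n$ be a closed orientable hyperbolic manifold, with $\Gamma<G$. (A non-orientable manifold may be replaced by its double cover.) Put $V=3+\vol(M)$. Let $A(M)\in[0,\infty]$ be the sum of the volumes of all closed immersed totally geodesic hypersurfaces of $M$.

\begin{theorem}\label{thm:main}
There exists $C>0$ depending only on $n$ with the following property. If $M$ is not arithmetic, then
\[
A(M)\le\exp\big(V^{C\log V}\big).
\]
\end{theorem}

Volumes of closed hyperbolic $(n-1)$-manifolds are bounded below, so the number of hypersurfaces obeys a bound of the same form.

We deduce Theorem~\ref{thm:main} from a sharper local statement: large hypersurfaces force the short closed geodesics to look arithmetic. By local rigidity we may assume that $\Gamma$ has algebraic entries \cite[Ch.~VI]{Ra}. For $\gamma\in\Gamma$, let $\len(\gamma)$ be the translation length and let $\tau(\gamma)$ be the trace of $\gamma$ on $\Sym^2\R^{n+1}$. We call $K=\Q(\tau(\gamma):\gamma\in\Gamma)$ the trace field.

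\begin{theorem}\label{thm:local}
There exists $C>0$ depending only on $n$ with the following property. Let $R\ge C\log V$, and suppose that $A(M)>\exp(R^C)$. Then:
\begin{enumerate}
\item If $\len(\gamma)\le R$, the eigenvalues of $\gamma$ are algebraic integers.
\item If $\len(\gamma)\le R$ and $\sigma\colon\Qb\to\C$ is an embedding that is not the identity on $K$, then every eigenvalue $z$ of $\gamma$ satisfies $\log|\sigma z|\le2\len(\gamma)/R$.
\item $[K:\Q]\le C\log V$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
Let $R\ge C\log V$. Then $A(M)\le\exp(R^C)$ in each of the following cases:
\begin{enumerate}
\item[(a)] some $\gamma$ with $\len(\gamma)\le R$ has non-integral trace;
\item[(b)] for some $\gamma\ne1$ with $\len(\gamma)\le R$, the numbers $\tau(\gamma^j)$, $j\ge1$, lie in a proper subfield of $K$;
\item[(c)] $[K:\Q]>C\log V$.
\end{enumerate}
\end{corollary}

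For (b), take $\sigma$ fixing the subfield but not $K$; it preserves the spectral radius $e^{\len(\gamma)}$. With $R$ of order $\log V$, the bound in the corollary is quasi-polynomial in $V$. Theorem~\ref{thm:main} is weaker only because non-arithmeticity may be hard to see on short geodesics. We do not know whether a polynomial bound always holds, and we do not treat cusps or higher codimension.

The proof uses neither Ratner's theorems nor superrigidity. It rests on the fact that, for $n\ge4$, two hypersurfaces meet in dimension at least $2$. The cosine of the angle between two lifts is an algebraic number, constant along their intersection. We show that the distribution of this exact number is the same in all positions, down to scale a negative power of the total volume of the hypersurfaces. This remains true in rare positions where a lift follows a chosen closed geodesic for a long time. There, a conjugate of the geodesic with a large eigenvalue imposes a linear constraint on the conjugate of the normal vector. Enough constraints determine that vector. Rotating around a pencil of hyperplanes then forces the conjugation to be trivial.

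Several ingredients have known antecedents. The equidistribution argument follows the pattern of \cite{LM}: a dimension estimate, followed by unipotent averaging in the spirit of Venkatesh \cite{Ve}. The first dimension estimate is a relative of the isolation bounds of Mohammadi and Oh \cite{MO}, and we count tangencies by the K\H ov\'ari--S\'os--Tur\'an argument. Twisting normal vectors by a field embedding is the starting point of \cite{BFMS,MM}, and restricting angles of intersection is the idea of \cite{FLMS}. As in \cite{LMMSW}, we control objects generated by short lattice elements through heights. The choice of embedding relies on Breuillard's height gap theorem \cite{Br}.

In \S\ref{sec:equi} we prove equidistribution of hypersurfaces, and in \S\ref{sec:pairs} we treat intersecting pairs. In \S\ref{sec:heights} we choose the embedding. Parts (1) and (2) of Theorem~\ref{thm:local} are proved in \S\ref{sec:proof}. Part (3) and Theorem~\ref{thm:main} are proved in \S\ref{sec:last}.

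\subsection*{Conventions}
The constants $c,C>0$ and all implied constants depend only on $n$, and may change from line to line. Reznikov \cite{Re} proved that for $n\ge4$ the injectivity radius of $M$ is at least $V^{-C}$. Hence the diameter is at most $V^C$.

We use the form $\ip{x,y}=-x_0y_0+x_1y_1+\dots+x_ny_n$ and the hyperboloid model of $\Hy^n$, with base point $o=e_0$. For $p\in\Hy^n$ put $|x|_p^2=\ip{x,x}+2\ip{x,p}^2$. Let $\cD=\{v:\ip{v,v}=1\}$, with a fixed invariant measure, and let $P_v=v^\perp\cap\Hy^n$. If $|\ip{v,w}|<1$, the angle $\theta(v,w)\in(0,\pi)$ is defined by $\cos\theta=\ip{v,w}$. Put $u_\theta=\cos\theta\,e_1+\sin\theta\,e_2$. The stabilizer of $e_1$ is $H\cong\SO(n-1,1)^\circ$, and that of $(e_1,e_2)$ is $H_2\cong\SO(n-2,1)^\circ$.

Let $X=\Gamma\backslash G$, with Haar probability measure $m$. Balls about the identity are written $B(b)$. We write $\cS$ for an $L^2$-Sobolev norm of sufficiently high order, taken with respect to the Haar probability measure.

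We fix a finite union $S$ of closed totally geodesic hypersurfaces, of total volume $A$, and we assume $\log A\ge C\log V$. Let $\cV=-\cV\subset\cD$ be the set of unit normals to the lifts of $S$. We call its elements \emph{sheets}. The set $Y=\{\Gamma g:ge_1\in\cV\}$ is a finite union of closed $H$-orbits, of volume $\asymp A$. Let $\mu$ be its normalized volume.

\section{Equidistribution of hypersurfaces}\label{sec:equi}

\subsection{Almost invariance}
The following lemma needs no spectral gap. This will allow us to use it on $Y$ as well as on $X$.

Let $k\ge3$ and $j\in\{1,2\}$ with $j\le k-2$, and let $J=\SO(j+1,1)^\circ<\SO(k,1)^\circ$. Let $\mathcal Z$ be a finite union of compact quotients of $\SO(k,1)^\circ$. The \emph{density at scale $b$} of a measure $\nu_0$ on $\mathcal Z$ is the density of its average over $B(b)$, with respect to the Haar probability measure. We write $\|\nu_0\|_b$ for the $L^2$-norm of this density.

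\begin{lemma}\label{lem:flat}
Let $\nu_0$ be a $J$-invariant measure whose density at scale $1$ is at most $V^C$. Let $\nu$ be a complex measure with $|\nu|\le\nu_0$. Let $T\ge1$ and $b\le1/T$, and suppose that $\|h_*\nu-\nu\|\le\epsilon$ for all $h\in J$ with $d(o,ho)\le\log T+1$. Then, for every unit vector $Z\in\mathfrak{so}(k,1)$ and every smooth $f$,
\[
|\nu(Zf)|\ll\big(T^{-j/2}\|\nu_0\|_b+V^CbT\big)\cS(f)+\epsilon\|f\|_{C^2}.
\]
If $\mathcal Z=X$, then moreover
\[
|\nu(f)-\nu(X)m(f)|\le V^C\big(T^{-j/2}\|\nu_0\|_b+bT+\epsilon\big)\cS(f).
\]
\end{lemma}

\begin{proof}
Let $\{n_x:x\in\R^{k-1}\}$ be a horospherical subgroup with $n_x\in J$ for $x\in\R^j$. Choose a diagonalizable $\mathsf a\in J$ with $n_x\mathsf a=\mathsf an_{Tx}$. The Lie algebra of $\{n_x\}$, its opposite, and their brackets span $\mathfrak{so}(k,1)$. So by symmetry it suffices to treat $Z$ tangent to $\{n_x\}$. Fix a smooth probability density $\chi$ with small support in $\R^j$, and put
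\[
F(y)=\int\chi(x)\,(Zf)(yn_x\mathsf a)\,dx .
\]
Then $\nu(Zf)=\nu(F)+O(\epsilon\|Zf\|_\infty)$.

Let $\pi$ be the regular representation, so that $F=\pi(\mathsf a)\int\chi(x)\pi(n_{Tx})Zf\,dx$. By the spectral theorem for $\R^{k-1}$, we have $\|F\|_2\ll\|q^{1/2}f\|_2$ for the multiplier
\[
q(\xi)=|\xi|^2|\widehat\chi(T\xi')|^2,
\]
where $\xi'$ is the projection of $\xi$ to $\R^j$. Since $j<k-1$, the average of $q$ over rotations of $\xi$ is $\ll T^{-j}|\xi|^{2-j}$. These rotations are induced by a subgroup $\SO(k-1)$. Therefore
\[
\int_{\SO(k-1)}\|q^{1/2}\pi(\rho)f'\|_2^2\,d\rho\ll T^{-j}\cS(f')^2
\]
for all smooth $f'$. Apply this to the derivatives of $f$ along $\SO(k-1)$, and use the Sobolev inequality on that compact group. We get $\|F\|_2\ll T^{-j/2}\cS(f)$.

Let $F_b$ be the average of $F$ over $B(b)$. Then $|\nu(F_b)|\le\|\nu_0\|_b\|F\|_2$. Conjugation by $n_x\mathsf a$ distorts $B(b)$ by a factor $O(T)$. Hence
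\[
|F-F_b|(y)\ll bT\int\chi(x)f^*(yn_x\mathsf a)\,dx,\qquad f^*(y)=\sup_{yB(C)}|\nabla Zf| .
\]
The measure $\nu_0$ is $J$-invariant, and $\nu_0(f^*)\le V^C\cS(f)$ by the local Sobolev inequality. This proves the first claim.

The space $X$ is connected and is covered by $V^C$ embedded balls of radius $V^{-C}$. So its Laplacian $\sum Z_i^2$ has spectral gap at least $V^{-C}$. Thus $f-m(f)=\sum Z_if_i$ with $\cS(f_i)\le V^C\cS(f)$, and the second claim follows.
\end{proof}

\subsection{Counting sheets}

\begin{proposition}\label{prop:equi}
There is $a\asymp A/\vol(M)$ such that for all $p\in\Hy^n$ and all smooth $f$ supported in $\{v\in\cD:|v|_p\le100\}$,
\[
\Big|a^{-1}\sum_{v\in\cV}f(v)-\int f\Big|\le A^{-c}\|f\|_{C^r}.
\]
Here $r=r(n)$, and derivatives are measured using $|\cdot|_p$.
\end{proposition}

\begin{proof}
Let $\nu_p$ be $A^{-1}$ times the counting measure on $\{v\in\cV:|v|_p\le10\}$. Its mass is at most $V^C$. Put
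\[
\mathsf n(b)=\sup_p\nu_p^{2}\{|v-w|_p\le b\},\qquad
\mathsf t(b)=\sup_p\nu_p^{2}\{|\ip{v,w}-1|\le b\}.
\]
Define a measure on $\cD$ by
\[
\varpi(\mathcal E)=A^{-1}\int_Y\#\{w\in\cV:g^{-1}w\in\mathcal E\}\,d\mu(\Gamma g).
\]
It is $H$-invariant. Let $\mathcal B_b$ be the ball of radius $b$ about $e_1$. From the definitions,
\begin{equation}\label{eq:pair}
\mathsf n(b)\le V^C\varpi(\mathcal B_{Cb}),\qquad\|\mu\|_b^2\le V^Cb^{-n}\varpi(\mathcal B_{Cb}).
\end{equation}

Apart from $\{e_1\}$, the $H$-orbits meeting $\mathcal B_b$ are components of the sets
\[
\{te_1+x:x\in e_1^\perp\setminus0,\ \ip{x,x}=1-t^2\},\qquad|t-1|\le b^2 .
\]
Suitably normalized, the invariant measure on such an orbit gives mass $\ll b^{n-2}$ to $\{|x|_o\le b\}$ and mass $\gg1$ to $\{|x|_o\le1\}$. Decomposing $\varpi$ into orbits, we obtain
\begin{equation}\label{eq:orbits}
\varpi(\mathcal B_b)\le A^{-1}+V^Cb^{n-2}\mathsf t(b^2).
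\end{equation}
In particular $\mathsf n(b)\le V^Cb^{n-2}$ for $b\ge A^{-1/n}$. By Cauchy--Schwarz, a set covered by $l$ balls of such a radius $b$ has
\begin{equation}\label{eq:cover}
\nu_p\text{-measure at most }V^C(lb^{n-2})^{1/2}.
\end{equation}

We claim that $\mathsf t(b^2)\le V^Cb^c$ in the same range. By H\"older's inequality, it suffices to bound the $\nu_p^{n}$-measure of the tuples $(v_1,\dots,v_{n-1},w)$ with $|\ip{v_i,w}-1|\le b^2$ for all $i$. Put $\rho=b^{1/n}$.

The points of $\cD$ of bounded norm within $\rho$ of a linear subspace of dimension at most $n-2$ are covered by $O(\rho^{3-n})$ balls of radius $\rho$. By \eqref{eq:cover}, the tuples in which some $v_i$ is within $\rho$ of the span of its predecessors have measure at most $V^C\rho^{1/2}$.

For the other tuples, $w$ lies within $O(b)$ of the affine plane $\{x:\ip{v_i,x}=1\text{ for all }i\}$. Every $2$-dimensional subspace contains a nonzero vector orthogonal to $p$. So on this plane the polynomial $\ip{x,x}-1$ has quadratic part of size $\gg1$, and it is $O(b)$ only on a set of area $\ll b^{1/2}$. Thus $w$ is confined to $O(b^{-3/2})$ balls of radius $b$. As $n\ge4$, these have measure at most $V^Cb^{1/4}$. The claim follows.

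By \eqref{eq:pair} and \eqref{eq:orbits}, we now have $\|\mu\|_b\le V^Cb^{-1+c_0}$ for $b=A^{-1/n}$ and some $c_0=c_0(n)>0$. Apply Lemma~\ref{lem:flat} with $\nu=\nu_0=\mu$, $j=2$, $\epsilon=0$ and $T=b^{-1+c_0/2}$. It gives $|\mu(f)-m(f)|\le A^{-c}\cS(f)$. The proposition follows by lifting a function on $\cD=G/H$ to a compactly supported function on $G$ and summing over $\Gamma$.
\end{proof}

\section{Pairs of hypersurfaces}\label{sec:pairs}

\subsection{Along one hypersurface}
We consider $\Gamma$-invariant functions $\psi(v,q)$ of a sheet $v$ and a point $q\in P_v$. We extend them to all $q\in\Hy^n$ by projecting $q$ to $P_v$. Call $\psi$ \emph{nearly constant} if for all $p\in\Hy^n$ and $\cN\ge2$,
\begin{equation}\label{eq:const}
a^{-1}\sum_{|v|_p\le\cN}\ \operatorname*{osc}_{q\in B(p,\log\cN)}\psi(v,q)\le A^{-c}\cN^C .
\end{equation}

Fix a smooth nonnegative kernel
\[
\mathsf k(v,q;w)=\phi_1\big(\theta(v,w)\big)\,\phi_2\big(d(q,P_v\cap P_w)\big)
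\]
with integral $1$ in $w$. Here $\phi_1$ is supported in $[\pi/3,2\pi/3]$ and symmetric about $\pi/2$, and $\phi_2$ is supported in $[0,1]$.

\begin{lemma}\label{lem:cond}
For every function $\chi\colon(0,\pi)\to[0,1]$, the function
\[
\psi_\chi(v,q)=a^{-1}\sum_{w\in\cV}\mathsf k(v,q;w)\chi\big(\theta(v,w)\big)
\]
is nearly constant, with constants independent of $\chi$.
\end{lemma}

No regularity of $\chi$ is assumed. We will use functions of a Galois conjugate of $\cos\theta$.

\begin{proof}
A pair of sheets $(v,w)$ with angle $\theta$ determines the coset $\{g:ge_1=v,\ gu_\theta=w\}$ of $H_2$. Sum the Haar measures on these cosets with coefficients $\phi_1(\theta)/(a\vol Y)$. This gives an $H_2$-invariant measure $\nu_0$ on $Y$. Let $\nu$ be the measure obtained by inserting the factor $\chi(\theta)$.

A coset that meets $gB(b)\cap gH$ has $w$ within $O(b)$ of the arc $\{gu_\theta\}$. For $b\ge A^{-c}$ there are $O(ab^{n-1})$ such $w$, by Proposition~\ref{prop:equi}. Since $\dim H-\dim H_2=n-1$, the density of $\nu_0$ at scale $b$ is $O(1)$.

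As $n\ge4$, the group $H_2$ contains $\SO(2,1)^\circ$. So Lemma~\ref{lem:flat} applies on $Y$ with $k=n-1$, $j=1$, $\epsilon=0$ and $b=T^{-2}$. It gives $|\nu(Zf)|\le A^{-c}\cS(f)$ for unit vectors $Z\in\operatorname{Lie}(H)$.

Now $\psi_\chi$ is the convolution of $\nu$ with a fixed function in $C_c^\infty(H)$. Every derivative of positive order of that function has integral zero, and so is a divergence. By duality, each such derivative of $\psi_\chi$, up to any fixed order, has $L^2(\mu)$-norm $\ll A^{-c}$. The local Sobolev inequality on $P_v$ gives \eqref{eq:const}, because a ball of radius $O(\log\cN)$ in $\Hy^n$ covers $M$ at most $(V\cN)^C$ times.
\end{proof}

\subsection{The distribution of the angle}
A \emph{weight} is a nearly constant function $\omega$ with values in $[0,1]$, even in $v$, whose mean $\bar\omega$ over $S$ is at least $1/2$.

For a smooth function $F$ on $\cD\times\cD$, put
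\[
\widetilde F(\theta)=\int_{G/H_2}F(ge_1,gu_\theta)\,dg .
\]
Say that $F$ has \emph{complexity at most $\cN$ at $q$} if it is supported where $|v|_q,|w|_q\le\cN$ and $|\ip{v,w}|\le1-1/\cN$, and has $C^r$-norm at most $\cN$ with respect to $|\cdot|_q$. For a function on $\cD$, we omit the condition on $\ip{v,w}$.

\begin{proposition}\label{prop:hom}
For each weight $\omega$ there is a measure $\beta$ on $(0,\pi)$, of mass $O(1)$, with the following property. For all $q\in\Hy^n$, all $f$ and $F$ of complexity at most $\cN$ at $q$, and all functions $\chi\colon(0,\pi)\to[0,1]$,
\begin{align*}
a^{-1}\sum_{v\in\cV}f(v)\omega(v,q)&=\bar\omega\int f+O(A^{-c}\cN^C),\\
a^{-2}\sum_{v,w\in\cV}F(v,w)\,\omega(v,q)\omega(w,q)\,\chi\big(\theta(v,w)\big)&=\int\widetilde F\chi\,d\beta+O(A^{-c}\cN^C).
\end{align*}
\end{proposition}

\begin{proof}
Sum the Haar measures on the cosets $\{g:ge_1=v,\ gu_\theta=w\}$ over all intersecting pairs, and divide by $a^2\vol X$. This gives an $H_2$-invariant measure $\nu_0$ on $X$. For $b\ge A^{-c}$, at most $O(ab^n\cdot ab^{n-1})$ of the cosets meet a ball of radius $b$. Since $\dim G-\dim H_2=2n-1$, the density of $\nu_0$ at scale $b$ is $O(1)$.

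Let $\nu_\chi$ be obtained by inserting the factor $\chi(\theta)\omega(v,go)\omega(w,go)$, and define $\beta$ by $\nu_\chi(X)=\int\chi\,d\beta$. By \eqref{eq:const}, Lemma~\ref{lem:flat} applies with $j=1$ and $\epsilon=A^{-c}T^C$. Taking $T$ to be a small power of $A$ and $b=T^{-2}$, we get
\begin{equation}\label{eq:nuchi}
\nu_\chi(\varphi)=m(\varphi)\int\chi\,d\beta+O(A^{-c}\cS(\varphi))
\end{equation}
for all smooth $\varphi$ and all complex $\chi$ with $|\chi|\le1$.

Write $F(ge_1,gu_\theta)=\int_{H_2}\widehat F(gh,\theta)\,dh$, where $\widehat F$ has $C^r$-norm at most $\cN^C$ and is supported where $d(go,q)\ll\log\cN$. Expand $\widehat F$ in a Fourier series in $\theta$. Apply \eqref{eq:nuchi} to the $l$-th coefficient, summed over $\Gamma$, with $\chi(\theta)e^{2il\theta}$ in place of $\chi$. Summing over $l$ gives the second formula, except that the weights are evaluated at points within $O(\log\cN)$ of $q$. By \eqref{eq:const} they may be evaluated at $q$.

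The first formula follows in the same way from Lemma~\ref{lem:flat}, applied to $\omega\mu\le\mu$.
\end{proof}

The function $\widetilde F$ does not change when $F$ is translated by an element of $G$. Thus the law of the exact number $\ip{v,w}$ is nearly the same, in total variation, in all positions.

\section{Heights and the choice of a place}\label{sec:heights}

Let $\Omega$ be the disjoint union, over all primes $\ell\le\infty$, of the sets of embeddings $\Qb\to\C_\ell$, where $\C_\infty=\C$. Each of these sets carries its Galois invariant probability measure. We use the Euclidean norm on $\C^k$ and the maximum norm on $\C_\ell^k$ for $\ell<\infty$. The height of $x\in\Qb^k$ is $h(x)=\int_\Omega\log^+\|\sigma x\|\,d\sigma$.

Let $\lambda_\sigma(\gamma)$ be the logarithm of the spectral radius of $\sigma(\gamma)$, and put $\hat h(\gamma)=\int\lambda_\sigma(\gamma)\,d\sigma$. For a finite set $\Phi\ni1$ in $\mathrm{SL}_{n+1}(\C_\ell)$, put $\Lambda(\Phi)=\lim_k\frac1k\log\max_{\gamma\in\Phi^k}\|\gamma\|$. We use three published results.
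\begin{enumerate}
\item[(B1)] (\cite{Bo}, \cite[\S2]{Br}.) The number $\Lambda(\Phi)$ exceeds the largest logarithm of the spectral radius of an element of $\Phi^C$ by at most $C$. For $\ell<\infty$ it does not exceed it.
\item[(B2)] (The height gap theorem \cite{Br}.) If $\Phi\subset\mathrm{SL}_{n+1}(\Qb)$ generates a group that is not virtually solvable, then $\int\Lambda(\sigma\Phi)\,d\sigma\ge c$.
\item[(B3)] (\cite{BF}, comparison of minimal and asymptotic displacement in symmetric spaces.) If $\Phi=\Phi^{-1}\subset\mathrm{SL}_{n+1}(\C)$ and $\Lambda(\Phi)<\epsilon<c$, then in some Hermitian norm every element of $\Phi$ has norm at most $1+C\sqrt\epsilon$.
\end{enumerate}
We also use a standard consequence of elimination theory. Consider a system of boundedly many polynomial equations of bounded degree, in boundedly many unknowns, with coefficients of height at most $\eta\ge1$. If it is solvable, it has a solution of height $\ll\eta$, and all its isolated solutions have height $\ll\eta$.

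\subsection{Groups generated by short elements}

\begin{lemma}\label{lem:dense}
Let $k\in\{n-1,n\}$ and $D\ge2$. Let $\Delta\backslash\Hy^k$ be a closed orientable hyperbolic manifold of volume at most $D$ and injectivity radius at least $1/D$. For every $p$, the elements of $\Delta$ moving $p$ by at most $C\log D$ generate a Zariski dense subgroup of $\SO(k,1)$.
\end{lemma}

\begin{proof}
Let $\Delta'$ be generated by the elements moving $p$ by at most $2t+2$. Then the image of $B(p,t+1)$ in $\Delta'\backslash\Hy^k$ embeds in the manifold. If $\Delta'$ is not Zariski dense, it preserves a proper totally geodesic subspace, since it has no parabolic elements.

The flow normal to this subspace commutes with $\Delta'$, is injective off the subspace, and expands volume by a factor $\gg e^t$ in time $t$. Applying it to $B(p,1/D)$ gives $e^tD^{-k}\ll D$.
\end{proof}

Write $W=\Qb^{n+1}$, and let $\Sym^2_0W$ be the irreducible complement of the invariant line in $\Sym^2W$. The span of the words of length at most $l$ in a representation grows with $l$ until it stabilizes. So Lemma~\ref{lem:dense} provides, for each $p\in\Hy^n$, a set $\bb_p\subset\Gamma$ of bounded size such that:
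\begin{itemize}
\item its elements move $p$ by at most $R_1=C\log V$;
\item it spans $\operatorname{End}(W)$, and it spans the subalgebra $\Qb\oplus\operatorname{End}(\Sym_0^2W)$ of $\operatorname{End}(\Sym^2W)$.
\end{itemize}
We choose these sets so that $\bb_{\gamma p}=\gamma\bb_p\gamma^{-1}$. Each generates a non-elementary group. We assume $R\ge CR_1$.

\begin{lemma}\label{lem:field}
The field $K$ is generated by the $\tau(\gamma)$ with $\len(\gamma)\le R$, and it contains the adjoint trace field of $\Gamma$.
\end{lemma}

\begin{proof}
Let $\sigma\in\operatorname{Gal}(\Qb/\Q)$ fix these numbers. Let $\pi$ be the representation on $\Sym_0^2W$, whose character is $\tau-1$, and let $\pi^\sigma$ be its conjugate.

The two characters agree on words of length at most $3$ in $\bb_p\cup\bb_q$ whenever $d(p,q)\le1$. Hence there is a unique algebra automorphism $\varphi_p$ with $\varphi_p(\pi(b))=\pi^\sigma(b)$ for $b\in\bb_p$, and $\varphi_p=\varphi_q$. So $\varphi=\varphi_p$ does not depend on $p$.

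By equivariance, $\pi^\sigma(\gamma)=\zeta(\gamma)\varphi(\pi(\gamma))$ for a character $\zeta$ of $\Gamma$, which has finite order because determinants are $1$. The Zariski closures of $\pi^\sigma(\Gamma)$ and $\varphi(\pi(\Gamma))$ are connected, so both equal the closure of the image of $\ker\zeta$. This group has trivial center, and so $\zeta=1$.

Thus $\pi^\sigma\cong\pi$, and $\sigma$ fixes $K$. The actions on the Lie algebras of the Zariski closures are then isomorphic too, so $\sigma$ fixes the adjoint traces.
\end{proof}

Put $n_2=\dim\Sym^2W$ and $R_2=n_2R$, and let
\[
\eta=1+\max\{\hat h(\gamma):\len(\gamma)\le R_2\}.
\]

\begin{lemma}\label{lem:heights}
For each $p\in\Hy^n$ there is an isometry $\iota_p$ from $W$ to $\Qb^{n+1}$ with the form $\sum x_iy_i$ such that
\[
h(\iota_p\gamma\iota_p^{-1})\ll(1+d(p,\gamma p))\,\eta,\qquad h(\iota_pv)\ll\eta\log A
\]
for all $\gamma\in\Gamma$ and all sheets $v$ with $|v|_p\le100$. In particular, sheets have algebraic coordinates.
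\end{lemma}

\begin{proof}
Consider tuples of orthogonal matrices that have the same traces as $\bb_p$ on words of length at most $3$. One of them has height $\ll\eta$. It is conjugate to $\bb_p$, and by irreducibility the conjugating map can be scaled to an isometry $\iota_p$. We may arrange that $\iota_{\gamma p}=\iota_p\gamma^{-1}$.

Let $d(p,q)\le1$. The tuple $\iota_p\bb_q\iota_p^{-1}$ is determined by the traces $\tr(bb')$ with $b\in\bb_p$ and $b'\in\bb_q$, so it has height $\ll\eta$. Up to sign, $\iota_q\iota_p^{-1}$ is the only orthogonal matrix conjugating it to $\iota_q\bb_q\iota_q^{-1}$. Hence $h(\iota_q\iota_p^{-1})\ll\eta$. Chaining along a geodesic bounds the height of $\iota_p\iota_{\gamma p}^{-1}=\iota_p\gamma\iota_p^{-1}$.

The stabilizer of $v$ in $\Gamma$ has covolume $\ll A$ in $P_v$. By Lemma~\ref{lem:dense}, the line through $v$ is the common fixed space of at most $n$ elements that move $p$ by $O(\log A)$. So $v$ is an isolated solution of these equations together with $\ip{v,v}=1$.
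\end{proof}

\subsection{Choosing the place}
Given $p$ and $\sigma\in\Omega$, write $v^\sigma=\sigma(\iota_pv)$ and $\gamma^\sigma=\sigma(\iota_p\gamma\iota_p^{-1})$. We also write $\ip{\cdot,\cdot}$ for the standard bilinear form on $\C_\ell^{n+1}$. Thus $\ip{v^\sigma,w^\sigma}=\sigma\ip{v,w}$ and $\|v^\sigma\|\ge1$.

\begin{proposition}\label{prop:place}
Suppose that (1) or (2) of Theorem~\ref{thm:local} fails, and put $N=R^C+\log\log A$. There are an element $\gamma_0$ with $R_2/2\le\len(\gamma_0)\le R_2$, a point $p$ on its axis, and $\sigma\in\Omega$ with the following properties. They hold after the absolute value and the norms on $\C_\ell$ are raised to a suitable positive power, which is at most $1$ if $\ell=\infty$.
\begin{enumerate}
\item[(a)] We have $c\le\lambda_\sigma(\gamma_0)\le1$ and $|2|\ge e^{-N}$. Also $\|\gamma^\sigma\|\le e^N$ for $\gamma\in\bb_p\cup\{\gamma_0\}$.
\item[(b)] For all vectors $u,x$ and all symmetric idempotent matrices $\Pi\ne0,1$,
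\[
\max_{b\in\bb_p}|\ip{u,b^\sigma x}|\ge e^{-N}\|u\|\|x\|,\qquad
\max_{b\in\bb_p}|\ip{\Pi b^\sigma x,\Pi b^\sigma x}|\ge e^{-N}\|x\|^2 .
\]
\item[(c)] The mean over $S$ of $a^{-1}\sum_w\mathsf k(v,q;w)\log^+|\sigma\ip{v,w}|$ is at most $N\log A$. So is the mean of
\[
\sum_i\log\|w_i^\sigma\|+\log^+|\det(w_0^\sigma,\dots,w_n^\sigma)|^{-1}
\]
over all linearly independent tuples of sheets with $|w_i|_p\le100$.
\item[(d)] If $\ell=\infty$, there is $\gamma'$ with $\len(\gamma')\ll R$ and $|\sigma\tau(\gamma')-\tau(\gamma')|\ge e^{-N}$, in the usual absolute value.
\end{enumerate}
\end{proposition}

\begin{proof}
We first find $\gamma_0$ with $\len(\gamma_0)\le R_2$ and a set $\Sigma\subset\Omega$ such that
\begin{equation}\label{eq:Sigma}
\int_\Sigma\lambda_\sigma(\gamma_0)\,d\sigma\ge\eta R^{-C},
\end{equation}
and such that every archimedean $\sigma\in\Sigma$ satisfies (d) and $\lambda_\sigma(\gamma_0)\ge c$.

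Call an archimedean $\sigma$ \emph{close on $\gamma_0$} if $|\sigma\tau(\gamma_0^j)-\tau(\gamma_0^j)|\le1$ for $1\le j\le n_2$. By Newton's identities, this implies $\lambda_\sigma(\gamma_0)\ll R_2$. If $\sigma$ is not close on $\gamma_0$, it satisfies (d). Let $C_1$ be a large constant.

\textsc{Case 1: $\eta\ge C_1R_2$.} Take $\gamma_0$ with $\hat h(\gamma_0)=\eta-1$. The archimedean embeddings that are close on $\gamma_0$, or that have $\lambda_\sigma(\gamma_0)<1$, contribute $O(R_2)$ to $\hat h(\gamma_0)$. Let $\Sigma$ be their complement in $\Omega$.

\textsc{Case 2: $\eta<C_1R_2$, and some $t=\tau(\gamma')$ with $\len(\gamma')\le R_2$ has degree $d\ge R^3$.} Apply (B2) to some $\bb_q\cup\{1\}$, and (B1) to a bounded power of this set. We obtain $\gamma_0$ with $\len(\gamma_0)\ll R_1$ and $\hat h(\gamma_0)\ge c_1$, where $c_1=c_1(n)>0$.

Suppose that $l$ conjugates of $t$ lie within $e^{-R^6}$ of $t$. We have $h(t)\ll R$, so the product formula for the discriminant of $t$ gives $l(l-1)R^6\ll d^2R$. Hence $l/d\ll R^{-5/2}$. So the embeddings that are close on $\gamma_0$ and satisfy $|\sigma t-t|\le e^{-R^6}$ contribute at most $c_1/4$ to $\hat h(\gamma_0)$. So do the archimedean embeddings with $\lambda_\sigma(\gamma_0)<c_1/4$. Let $\Sigma$ be the complement of these two sets.

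\textsc{Case 3: $\eta<C_1R_2$, and all such $t$ have degree less than $R^3$.} By hypothesis, after passing to a power, there are $\gamma_0$ with $\len(\gamma_0)\le R$ and $\sigma_0\in\Omega$ of one of two kinds. Either $\sigma_0$ is non-archimedean and $\lambda_{\sigma_0}(\gamma_0)>0$, or $\sigma_0$ is archimedean, is nontrivial on $K$, and has $\lambda_{\sigma_0}(\gamma_0)\ge1$. In the second case, Lemma~\ref{lem:field} gives $\gamma'$ with $\len(\gamma')\le R$ and $\sigma_0\tau(\gamma')\ne\tau(\gamma')$.

The numbers $\tau(\gamma_0^j)$ for $j\le n_2$, together with $\tau(\gamma')$ in the second case, generate a field of degree at most $R^C$. Let $\Sigma$ consist of the embeddings agreeing with $\sigma_0$ on this field. It has measure at least $R^{-C}$, and $\lambda_\sigma(\gamma_0)$ is constant on it. In the non-archimedean case this constant is at least $R^{-C}$, by the degree bound. In the archimedean case (d) follows from Liouville's inequality.

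\smallskip
In all cases we now replace $\gamma_0$ by a power whose length lies in $[R_2/2,R_2]$. This preserves the properties of $\Sigma$. Choose $p$ on its axis.

Select from $\bb_p$ a basis of each of the two algebras that it spans. Let $d_1,d_2\ne0$ be the Gram determinants of these bases for the trace forms. Let $\mathsf B(\sigma)$ be the sum of the following quantities:
\begin{itemize}
\item $\log\|\gamma^\sigma\|$ for $\gamma\in\bb_p\cup\{\gamma_0\}$;
\item $\log^+|\sigma x|^{-1}$ for $x=d_1,\ d_2,\ 2(n+1)$;
\item the two means in (c), divided by $\log A$.
\end{itemize}
By Lemma~\ref{lem:heights} and the product formula, $\int\mathsf B\ll R\eta$. By \eqref{eq:Sigma}, some $\sigma\in\Sigma$ has $\lambda=\lambda_\sigma(\gamma_0)>0$ and $\mathsf B(\sigma)\le R^C\lambda$. Raise the absolute value to the power $1/\lambda$ if $\ell<\infty$, and to the power $\min(1,1/\lambda)$ if $\ell=\infty$. This gives (a), (c) and (d).

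By Cramer's rule, every element of norm $O(1)$ in either algebra is a combination of the images of the $b^\sigma$, with coefficients at most $e^{R^C}$. This gives the first inequality in (b). For the second, write
\[
\ip{\Pi b^\sigma x,\Pi b^\sigma x}=\tr\big(\Pi\cdot\Sym^2(b^\sigma)(xx^T)\big).
\]
The trace-free parts of $\Pi$ and $xx^T$ have norms $\gg1$ and $\gg\|x\|^2$ respectively. So a suitable element of $\operatorname{End}(\Sym^2_0)$ of norm $1$, put in place of $\Sym^2(b^\sigma)$, gives a value at least $e^{-R^C}\|x\|^2$. The inequality follows.
\end{proof}

\section{Proof of Theorem~\ref{thm:local}}\label{sec:proof}

Suppose that $A(M)>\exp(R^C)$ and that (1) or (2) fails. Choose $S$ with $A>\exp(R^C)$, and take $\gamma_0,p,\sigma,N$ from Proposition~\ref{prop:place}. Since the constant in the theorem is large, $\log A$ exceeds any fixed power of $N$ that we need. Absolute values and norms over $\C_\ell$ are the rescaled ones. They still satisfy the triangle inequality.

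\subsection{Discarding large sheets}

\begin{lemma}\label{lem:weight}
There is a weight $\omega$ such that $\|v^\sigma\|\le A^{CN}$ whenever $|v|_p\le2$, $d(p,q)\le1$ and $\omega(v,q)>0$.
\end{lemma}

\begin{proof}
Let $C_2$ be a large constant, and let $\chi$ be the indicator of the algebraic values of $\cos\theta$ with $|\sigma\cos\theta|>A^{C_2N}$. By (c), the mean of $\psi_\chi$ over $S$ is at most $1/C_2$. Put $\omega=g\circ\psi_\chi$, where $g\colon[0,\infty)\to[0,1]$ is smooth, equals $1$ on $[0,1/4]$, and vanishes on $[1/2,\infty)$. By Lemma~\ref{lem:cond}, $\omega$ is a weight.

Let $v$ and $q$ be as in the statement. Then $\psi_\chi(v,q)<1/2$. By Proposition~\ref{prop:equi}, a proportion $\gg1$ of the sheets with $|w|_p\le100$ satisfy $|\ip{v^\sigma,w^\sigma}|\le A^{C_2N}$, and only a negligible proportion of the $(n+1)$-tuples of sheets in this range are dependent. If $C_2$ is large, (c) therefore provides $w_0,\dots,w_n$ satisfying the same inequality, with
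\[
\|w_i^\sigma\|\le A^{C_2N},\qquad|\det(w_0^\sigma,\dots,w_n^\sigma)|\ge A^{-C_2N}.
\]
Cramer's rule bounds $v^\sigma$.
\end{proof}

Let $\kappa>0$ be small in terms of $n$. Put
\[
T=\Big\lfloor\frac{\kappa\log A}{\len(\gamma_0)}\Big\rfloor,\quad L=T\lambda_\sigma(\gamma_0),\quad s=\frac{\kappa^3}{N},\quad\epsilon=e^{-sL/2},\quad\delta=A^{-3\kappa}.
\]
Then $L$ and $sL$ exceed any fixed power of $N$, while $e^{CNs}\ll1$ and $\epsilon\ge A^{-\kappa^4}$. All test functions below have complexity at most $A^{C\kappa}$. So the errors in Proposition~\ref{prop:hom} and in \eqref{eq:const} are at most $A^{-c}$, with $c$ independent of $\kappa$.

Fix a smooth $\phi\colon[0,\infty)\to[0,1]$ that equals $1$ near $0$ and is supported in $[0,1]$. The \emph{cell} $U(u,q)$ is the probability measure on $\cV$ proportional to $\phi(|v-u|_q/\delta)\,\omega(v,q)$.

Call $U=U(u,q)$ \emph{adapted to $\gamma\in\Gamma$} if $d(p,q)\le1$ and all $v$ with $|v-u|_q\le\delta$ satisfy
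\[
|\ip{v,p}|\le A^{-\kappa/2},\qquad|\ip{v,\gamma p}|\le A^{-\kappa/2}.
\]

\subsection{Linear constraints on a conjugate sheet}

\begin{lemma}\label{lem:moment}
There are a vector $x\in\C_\ell^{n+1}$ of norm $1$ and a number $\Psi\ge1$ with the following property. Suppose that $d(p,\gamma p)\le2\kappa\log A$, that $\|\gamma^\sigma\|\le A^{CN}$, and that $U$ is adapted to $\gamma$. Then
\[
\E_U|\ip{v^\sigma,\gamma^\sigma x}|^s\ll\Psi\ll\E_U\|v^\sigma\|^s .
\]
\end{lemma}

\begin{proof}
Put $\rho=A^{-\kappa^2}$. Let $w$ be a random sheet with law proportional to $\phi(|\ip{w,p}|/\rho)\,\omega(w,p)$. Define
\[
Q(u)=\big(\E|\ip{u,w^\sigma}|^s\big)^{1/s}.
\]
This function is homogeneous and $Q^s$ is subadditive. It is comparable to the norm (with constants on which we do not rely), because the finitely many values of $w$ span.

We claim that there is a number $\Psi_0$, independent of $U$ and $\gamma$, such that
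\begin{equation}\label{eq:Psi}
\E_U\,Q\big((\gamma^{-1}v)^\sigma\big)^s=\Psi_0+O(1).
\end{equation}
The left side is $\E|\sigma\ip{v,\gamma w}|^s$. By Lemma~\ref{lem:weight}, the integrand is at most $A^{C\kappa^3}$. We truncate it at this level, obtaining a bounded function of the angle.

Both $P_v$ and $P_{\gamma w}$ pass very near $\gamma p$. So the pairs with $|\ip{v,\gamma w}|\ge1-2\rho$ have probability $\ll\rho$, and we may remove them by a smooth cutoff at a cost $O(1)$. By \eqref{eq:const} and $\Gamma$-invariance, we may evaluate both weights at $\gamma p$.

Now apply Proposition~\ref{prop:hom} at $\gamma p$. Fix $v$, and integrate $\phi(|\ip{w',\gamma p}|/\rho)$ over all $w'\in\cD$ making an angle $\theta$ with $v$. By $G$-invariance, the result depends only on $\theta$ and $\ip{v,\gamma p}$. On the support of the cutoff, it is Lipschitz in $\ip{v,\gamma p}$ with constant $\rho^{-C}$. So, after normalization, $\widetilde F$ is independent of $U$ and $\gamma$ up to $O(\rho^{-C}A^{-\kappa/2})$. This proves \eqref{eq:Psi}.

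Next choose a basis $u_0,\dots,u_n$ maximizing $|\det(u_j)|/\prod Q(u_j)$ within a factor $2$. Let $x_0,\dots,x_n$ be the dual basis. Replacing $u_j$ by $u$ in the determinant shows that $|\ip{u,x_j}|Q(u_j)\le2Q(u)$ for all $u$. Let $m_*$ be the largest of the numbers $\|x_j\|Q(u_j)$, and let $x$ be the corresponding $x_j$, scaled to have norm $1$. Then
\[
m_*|\ip{u,x}|\le2Q(u),\qquad Q(u)^s\le(n+1)m_*^s\|u\|^s .
\]
Since $\|w^\sigma\|\ge1$, the second inequality applied to the coordinate vectors gives $m_*^s\gg1$. Put $\Psi=1+|\Psi_0|/m_*^s$. The two bounds in the lemma follow from \eqref{eq:Psi} for $\gamma$ and for the identity, respectively.
\end{proof}

We now choose the elements to which the lemma will be applied. Newton interpolation at the eigenvalues shows that $\|(\gamma_0^\sigma)^{jT}\|=e^{|j|L+O(N)}$ for $|j|\le2$. Here we use that $\gamma_0^\sigma$ is orthogonal and that $\log T\ll N$.

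By two applications of (b), there are $b_1,b_2\in\bb_p$ with
\[
|\ip{(\gamma_0^{2T}b_1)^\sigma x,b_2^\sigma x}|\ge e^{2L-CN}.
\]
Put $\gamma_1=\gamma_0^Tb_1$ and $\gamma_2=\gamma_0^{-T}b_2$. In general we write $y_i=\gamma_i^\sigma x$. Since $|\ip{y_i,y_i}|\le1$, the Gram determinant of $y_1,y_2$ has size $e^{4L+O(N)}$, and both vectors have norm $e^{L+O(N)}$.

For $3\le i\le n$, put $\gamma_i=b_i\gamma_1$. We choose $b_i\in\bb_p$ by the second inequality in (b), applied to the projection onto the orthogonal complement of $y_1,\dots,y_{i-1}$. Then $\|y_i\|=e^{L+O(N)}$, and the Gram determinant of $y_1,\dots,y_i$ has size $e^{2iL+O(N)}$.

It follows that $E=\{y_1,\dots,y_{n-1}\}^\perp$ has a basis $\mathbf e,\mathbf e'$, orthonormal for the bilinear form, whose vectors have norm at most $e^{CN}$, and with $\mathbf e\perp y_n$. Finally, use (b) to choose $\gamma_{n+1}=b_{n+1}\gamma_1$ with
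\begin{equation}\label{eq:last}
|\ip{\mathbf e,y_{n+1}}|\ge e^{L-CN},\qquad\|y_{n+1}\|\le e^{L+CN}.
\end{equation}
All the $\gamma_i$ satisfy the hypotheses on $\gamma$ in Lemma~\ref{lem:moment}.

The points $\gamma_1p$ and $\gamma_2p$ lie within $R_1$ of the axis of $\gamma_0$, far out on opposite sides of $p$. So the geodesic between them contains a point $p'$ with $d(p,p')\le A^{-2\kappa/3}$.

Choose $v_0\in\cD$ orthogonal to $\gamma_1p,\dots,\gamma_np$. Choose $v'\in\cD$ orthogonal to $\gamma_1p,\dots,\gamma_{n-1}p$ and to $\gamma_{n+1}p$. Both lie in a positive definite plane orthogonal to $\gamma_1p,\dots,\gamma_{n-1}p$, and hence to $p'$. Let $v_\alpha$ be the rotation of $v_0$ through the angle $\alpha$ in this plane, with $v'=v_{\alpha'}$. Put $U_\alpha=U(v_\alpha,p')$. Then:
\begin{itemize}
\item every $U_\alpha$ is adapted to $\gamma_1,\dots,\gamma_{n-1}$;
\item $U_\alpha$ is also adapted to $\gamma_n$ if $|\alpha|\le100\delta$;
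\item $U_{\alpha'}$ is also adapted to $\gamma_{n+1}$.
\end{itemize}

Since $\ip{v^\sigma,v^\sigma}=1$, the component of $v^\sigma$ along $\mathbf e$ is controlled by its component in the span of $y_1,\dots,y_n$. This gives
\[
\|v^\sigma\|\le e^{CN}\Big(1+e^{-L}\max_{i\le n}|\ip{v^\sigma,y_i}|\Big).
\]
Applying Lemma~\ref{lem:moment} to $U_0$, we get $\Psi\ll1+e^{-sL}\Psi$. Hence $\Psi\ll1$. By Markov's inequality, for every cell $U$ adapted to $\gamma_i$,
\begin{equation}\label{eq:orth}
|\ip{v^\sigma,y_i}|\le e^{L/2}\quad\text{with $U$-probability }1-O(\epsilon).
\end{equation}

\subsection{Rotating around the pencil}
We say that an event is \emph{likely} if it has probability $1-O(\epsilon)$. We write $z\approx z'$ for $|z-z'|\le e^{-cL}\max(1,|z|)$, where $c$ may decrease a bounded number of times.

By \eqref{eq:orth}, for $v$ drawn from any $U_\alpha$, it is likely that $v^\sigma$ is within $e^{-L/3}$ of its projection to $E$. Write this projection as
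\[
z\,\frac{\mathbf e+i\mathbf e'}2+z'\,\frac{\mathbf e-i\mathbf e'}2 .
\]
Then $zz'\approx1$, and we put $\xi(v)=z/z'$. For two such sheets, a direct computation gives
\begin{equation}\label{eq:X}
4\,\sigma\ip{v,w}^2-2\approx\frac{\xi(v)}{\xi(w)}+\frac{\xi(w)}{\xi(v)} .
\end{equation}
If $|\alpha|\le100\delta$, it is also likely that $v^\sigma$ is within $e^{-cL}$ of $\pm\mathbf e$, and then $\xi(v)\approx1$.

Let $10\delta\le\theta\le\pi-10\delta$, and draw $v$ and $w$ independently from $U_\alpha$ and $U_{\alpha+\theta}$. The rotations of our plane belong to $G$ and fix $p'$. By Proposition~\ref{prop:hom},
\begin{equation}\label{eq:law}
\text{the law of $\ip{v,w}$ is independent of $\alpha$, up to $A^{-c}$ in total variation.}
\end{equation}

Take $\theta\in[10\delta,40\delta]$. For $\alpha=0$, it is likely that $\sigma\ip{v,w}^2\approx1$. By \eqref{eq:law} this holds for every $\alpha$, and by \eqref{eq:X} it is likely that $\xi(v)/\xi(w)\approx1$. Since $v$ and $w$ are independent, there are numbers $\xi_\alpha\ne0$ such that $\xi(v)/\xi_\alpha\approx1$ is likely under $U_\alpha$. They satisfy
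\begin{equation}\label{eq:cont}
\xi_0\approx1,\qquad\xi_{\alpha+\theta}/\xi_\alpha\approx1\quad\text{for all }\alpha\text{ and all }|\theta|\le30\delta .
\end{equation}
Since $\omega$ is even, $U_{\alpha+\pi}=-U_\alpha$. So we may take $\xi_{\alpha+\pi}=\xi_\alpha$.

We cannot have $\xi_{\alpha'}\approx1$. Otherwise, under $U_{\alpha'}$, the vector $v^\sigma$ would likely be within $e^{-cL}$ of $\pm\mathbf e$. Then \eqref{eq:last} would contradict \eqref{eq:orth} for $i=n+1$.

If $\ell<\infty$, then \eqref{eq:cont} and the ultrametric inequality give $\xi_\alpha\approx1$ for all $\alpha$. This is a contradiction. So $\ell=\infty$.

\begin{lemma}\label{lem:char}
There is an integer $k\ge1$ with $k\delta\le e^{-cL}$ and the following property. Let $u,u'\in\cD$ have angle $\theta\in[10\delta,\pi-10\delta]$, and let $q\in P_u\cap P_{u'}$. For $v$ and $w$ drawn independently from $U(u,q)$ and $U(u',q)$, it is likely that
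\[
\sigma\ip{v,w}^2\approx\cos^2(k\theta).
\]
\end{lemma}

\begin{proof}
Put $\zeta(\alpha,\theta)=\xi_{\alpha+\theta}/\xi_\alpha$. By \eqref{eq:X}, \eqref{eq:law} and \eqref{eq:cont}, the quantity $\zeta+\zeta^{-1}$ is independent of $\alpha$, up to $\approx$. So for each $\alpha$, either $\zeta(\alpha,\theta)/\zeta(0,\theta)\approx1$ or $\zeta(\alpha,\theta)\zeta(0,\theta)\approx1$.

If $\zeta(0,\theta)^2\approx1$, the two alternatives agree. Otherwise \eqref{eq:cont} prevents a jump from the first to the second as $\alpha$ increases from $0$. Thus the first always holds, and $\theta\mapsto\zeta(0,\theta)$ is a homomorphism $\R/\pi\Z\to\C^\times$ up to factors $\approx1$.

Restrict this map to a finite cyclic subgroup with spacing between $\delta$ and $2\delta$. Averaging the logarithm of the multiplicative defect over one variable produces a character that agrees with it up to factors $\approx1$. With \eqref{eq:cont}, this gives $\xi_\alpha\approx e^{\pm2ik\alpha}$ for all $\alpha$, for an integer $k\ge0$ with $k\delta\le e^{-cL}$. We have $k\ne0$ because $\xi_{\alpha'}\not\approx1$.

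Now \eqref{eq:X} proves the lemma for $(u,u',q)=(v_0,v_\theta,p')$. Every other triple is a $G$-translate of one of these, so Proposition~\ref{prop:hom} gives the general case.
\end{proof}

\subsection{Completion of the proof of (1) and (2)}
We return to the usual absolute value on $\C$. The errors $e^{-cL}$ can only become smaller.

First we show that $k=1$. Suppose $k\ge2$. We claim that there are unit vectors $u_i,u_j'\in p^\perp$, for $0\le i,j\le n_2$, with all angles $\theta(u_i,u_j')$ in $[c/k,\pi-c/k]$ and
\begin{equation}\label{eq:rank}
\big|\det\big(\cos^2(k\theta(u_i,u'_j))\big)_{i,j}\big|\ge c .
\end{equation}

For each fixed $k$, the kernel $\cos^2(k\theta)$ is a polynomial of degree $2k$ in $\cos\theta$. Its rank on the sphere $S^{n-1}$ is at least the dimension of the spherical harmonics of degree $2k$. That dimension is at least $\binom{n+3}4-\binom{n+1}2>n_2$. So generic vectors give a nonzero determinant.

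For large $k$, take the vectors at mutual distances of order $1/k$. The kernel then converges to $\cos^2|x-y|$ on $\R^{n-1}$. This has infinite rank, since a radial exponential polynomial in at least two variables is a polynomial. The claim follows.

Draw sheets $v_i$ and $w_j$ from the cells $U(u_i,p)$ and $U(u_j',p)$. The matrix $(\sigma\ip{v_i,w_j}^2)$ has rank at most $\dim\Sym^2W=n_2$, so it is singular. This contradicts Lemma~\ref{lem:char} and \eqref{eq:rank}. Hence $k=1$.

Finally, let $\gamma'$ be as in Proposition~\ref{prop:place}(d), and let $p_1$ lie on its axis. The hyperplanes containing this axis correspond to the unit vectors of a Euclidean space of dimension $n-1\ge3$. So there are such unit vectors $u,u'$ with $u$ orthogonal to both $u'$ and $\gamma'u'$.

Choose $u_1,\dots,u_{n_2}\in\cD$ within $e^{-CR}$ of $u$, and $u'_1,\dots,u'_{n_2}\in\cD$ within $e^{-CR}$ of $u'$. No nonzero quadratic form vanishes on an open subset of $\cD$. So we can arrange that the squares of the vectors in each family form a basis of $\Sym^2\R^{n+1}$, with determinant at least $e^{-C'R}$ for some $C'=C'(n)$. Each $P_{u_i}$ meets both $P_{u_j'}$ and $P_{\gamma'u_j'}$ near $p_1$, at nearly a right angle.

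Draw $v_i$ and $w_j$ independently from cells about $u_i$ and $u_j'$, based at $p_1$, with the radius $\delta$ replaced by $\delta e^{-CR}$. By \eqref{eq:const}, the laws of $(v_i,w_j)$ and $(v_i,\gamma'w_j)$ are at most $e^{O(R)}$ times laws appearing in Lemma~\ref{lem:char}, up to an error $A^{-c}$. Since $e^{O(R)}\epsilon$ is small, there is a choice of sheets for which the matrices
\[
\mathsf M=\big(\ip{v_i,w_j}^2\big),\qquad\mathsf M'=\big(\ip{v_i,\gamma'w_j}^2\big)
\]
both differ from their $\sigma$-conjugates by at most $e^{-cL}$. Moreover $\|\mathsf M^{-1}\|\le e^{O(R)}$, and $\tau(\gamma')=\tr(\mathsf M^{-1}\mathsf M')$ exactly. Therefore
\[
|\sigma\tau(\gamma')-\tau(\gamma')|\le e^{O(R)-cL}<e^{-N}.
\]
This contradicts (d), and proves (1) and (2). \qed

\section{Proof of Theorem~\ref{thm:main}}\label{sec:last}

\subsection{The degree of the trace field}
Assume the hypotheses of Theorem~\ref{thm:local}. For $d(p,q)\le1$, let $\Phi$ consist of $1$, the elements of $\bb_p\cup\bb_q$, and their inverses.

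By (1) and (B1), $\Lambda(\sigma\Phi)=0$ for non-archimedean $\sigma$. If $\sigma$ is archimedean and nontrivial on $K$, apply (B1) to $\Phi^l$ with $l=\lfloor cR/R_1\rfloor$. With (2), this gives
\begin{equation}\label{eq:small}
\Lambda(\sigma\Phi)\ll R_1/R .
\end{equation}
The archimedean embeddings that are trivial on $K$ have measure $1/[K:\Q]$. They preserve spectral radii, so they satisfy $\Lambda(\sigma\Phi)\ll R_1$. Thus (B2) gives
\[
c\le CR_1/[K:\Q]+CR_1/R .
\]
Since $R$ is a large multiple of $R_1$, we get $[K:\Q]\ll\log V$. This is part (3) of Theorem~\ref{thm:local}.

\subsection{Arithmeticity}
Take $R=V^{C_3\log V}$ with $C_3$ large, and suppose that $A(M)>\exp(R^C)$. We show that $\sigma(\Gamma)$ is bounded whenever $\sigma$ is non-archimedean, or is archimedean and nontrivial on $K$. By Lemma~\ref{lem:field} and the standard arithmeticity criterion (\cite{Vi}; see \cite[\S3]{BFMS}), this implies that $\Gamma$ is arithmetic.

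The group $\Gamma$ is generated by elements moving $o$ by at most $V^C$. By (1) and (B1), all its eigenvalues are algebraic integers. Since $\Gamma$ spans $\operatorname{End}(W)$, it is bounded at every non-archimedean place.

Let $\sigma$ be archimedean and nontrivial on $K$, and let $\Phi$ be as above. By \eqref{eq:small} and (B3), there is a Hermitian norm in which $\sigma\Phi$ is within $\epsilon_1=C\sqrt{R_1/R}$ of the unitary group. Since $\tr\gamma=\tr\gamma^{-1}$, we get
\[
|\operatorname{Im}\sigma\tr\gamma|\ll\epsilon_1\qquad(\gamma\in\Phi^3).
\]
Each such trace is an algebraic integer of bounded degree over $K$, hence of degree $\ll R_1$ over $\Q$. Its conjugates are $O(1)$, apart from boundedly many of size at most $e^{CR_1}$. Its discriminant is a nonzero integer, so distinct conjugates differ by at least $e^{-CR_1^2}$. For large $C_3$ this is much greater than $\epsilon_1$. Hence $\sigma\tr\gamma$ is real.

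Choose a basis $b_1,b_2,\dots$ of $\operatorname{End}(W)$ from $\bb_p$. By what we have just shown, the real span $\mathcal A$ of the $\sigma(b_i)$ is an algebra containing $\sigma\Phi$.

The real symmetric matrix $\big(\sigma\tr(b_ib_j^{-1})\big)$ has bounded entries and is within $O(\epsilon_1)$ of a positive semidefinite Hermitian matrix. Its determinant is a conjugate of a nonzero algebraic integer, with degree and conjugates bounded as above. So the determinant has absolute value at least $e^{-CR_1^2}$, and the matrix is positive definite.

This matrix represents the form $\tr(xy^*)$ on $\mathcal A$, where $*$ is the adjoint for $\ip{\cdot,\cdot}$. The form is invariant under left multiplication by $\sigma\Phi$. Hence $\sigma\Phi$ generates a bounded group, which preserves a positive definite Hermitian form on $\C^{n+1}$.

By irreducibility, $\sigma(\bb_p)$ preserves only one such form $\mathsf h_p$, up to scale. We have shown that $\mathsf h_p$ and $\mathsf h_q$ are proportional when $d(p,q)\le1$, and so they are proportional for all $p$ and $q$. Since $\bb_{\gamma p}=\gamma\bb_p\gamma^{-1}$ and $\det\gamma=1$, the whole group $\sigma(\Gamma)$ preserves $\mathsf h_p$. So it is bounded, and Theorem~\ref{thm:main} follows. \qed

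\end{document}
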